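\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper, margin=2.7cm]{geometry}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\def\d{\,\mathrm{d}}
\def\p{\partial}
\def\1{\mathbf{1}}
\def\e{\varepsilon}
\newcommand{\cL}{\mathcal{L}^*}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{hyp}{Hypothesis}[section]
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{The scaling hypothesis for slowly varying coagulation kernels via Harris's method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider Smoluchowski's coagulation equation with a homogeneous, power-like kernel whose logarithmic derivatives are small. We prove that there is exactly one self-similar profile of unit mass and that it attracts all solutions of unit mass, at an algebraic rate if the initial datum has a moment of order $5/4$. The result covers the kernels $x^\alpha y^\beta+x^\beta y^\alpha$ for all small exponents of either sign, and in particular the product kernel of small positive homogeneity. The twice integrated difference of two solutions is dominated by a positive, non-conservative linear equation, which we treat by an $h$-transform and a Harris-type argument. The main estimate is a lower bound on the rate at which small clusters are absorbed, uniform in the exponents.
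\end{abstract}

\tableofcontents

\section{Introduction and main result}
\label{sec:intro}

Smoluchowski's coagulation equation is the basic mean-field model for clusters that grow by merging in pairs. It is used for aerosols, colloids and polymers, and in astrophysics; see the surveys \cite{A99,L03}. It reads
\begin{equation}\label{eq:smol}
\frac{\p}{\p t}f(t,x)=\frac12\int_0^xK(x-y,y)f(t,x-y)f(t,y)\d y-f(t,x)\int_0^\infty K(x,y)f(t,y)\d y,
\end{equation}
where $f(t,x)$ is the number density of clusters of size $x>0$ at time $t\ge0$. The \emph{coagulation kernel} $K(x,y)$ is the rate at which clusters of sizes $x$ and $y$ merge, and we take it homogeneous of degree $\lambda<1$. The standard family of examples is
\begin{equation}\label{eq:family}
K(x,y)=x^\alpha y^\beta+x^\beta y^\alpha,\qquad \alpha\le\beta,\quad \lambda=\alpha+\beta .
\end{equation}
The sign of $\alpha$ decides how readily a large cluster captures a very small one. The cases $\alpha>0$, $\alpha=0$ and $\alpha<0$ are the classes I, II and III of van Dongen and Ernst \cite{DE88}, and $\alpha=\beta>0$ gives the \emph{product kernel}.

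The mass $\int xf(t,x)\d x$ is conserved while the typical size grows. The \emph{scaling hypothesis} \cite{FW66,DE88} asserts that every solution of unit mass behaves for large times like
\begin{equation}\label{eq:selfsim}
f^*(t,x)=\frac1{s(t)^2}F\Big(\frac x{s(t)}\Big),\qquad s(t):=\big((1-\lambda)t\big)^{\frac1{1-\lambda}},
\end{equation}
with a \emph{profile} $F$ that does not depend on the initial datum. For the constant kernel this follows from an explicit Laplace transform, and the domains of attraction were determined in \cite{MP04}. For wide classes of other kernels profiles exist \cite{FL05,EMR05,EM06}, but little is known about their uniqueness. It was proved for perturbations of the constant kernel of homogeneity zero in \cite{NTV16,T21} and for $K=2(xy)^{\alpha}$ with $\alpha<0$ in \cite{L18}. For \eqref{eq:family} with $\alpha\le0$ there is a conditional uniqueness result in \cite{CM11}. The closest earlier work is that of Ca\~nizo and Throm \cite{CT21}, who proved the scaling hypothesis for small bounded perturbations of the constant kernel, again of homogeneity zero. Some restriction on the kernel is needed, since solutions oscillate for the diagonal kernel \cite{LNV18}.

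\medskip

Class I has an additional difficulty. Its profiles are of order $x^{-1-\lambda}$ near the origin, in an averaged sense \cite{EM06,NV11}, and they carry infinitely many clusters. Simulations for the product kernel show large oscillations of $x^{1+\lambda}F(x)$ in the variable $\log x$ when $\lambda$ is small \cite{FiL04}. McLeod, Niethammer and Vel\'azquez \cite{MNV11} explained them by a formal expansion as $\lambda\to0$. The limit of small exponents is therefore singular.

\medskip

Our approach is related to the work of Ca\~nizo, Gabriel and Yolda\c{s} \cite{CGY21} on the growth-fragmentation equation, which is linear and positive but not conservative. They construct a positive dual eigenfunction, use it in a Doob $h$-transform, and verify the conditions of Harris's theorem with a weight that is a sum of two powers. Equation \eqref{eq:smol} is neither linear nor order preserving. However, if the difference of two solutions is integrated twice in size, then its absolute value is a subsolution of a positive linear equation, for which, like them, we prove a Foster--Lyapunov condition. Our argument differs from theirs in two main respects. The coefficients depend on time and on the solutions, so we use an explicit supersolution of the dual problem in place of an eigenfunction. Also, the transformed process is killed, so no coupling is needed. The role of the minorisation condition is taken by a lower bound on the killing rate at small sizes.

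The distance we use is a weighted version of Zolotarev's metric of order two \cite{Z76}. Fournier and Lauren\c{c}ot \cite{FL06} used the once integrated difference to prove well-posedness for \eqref{eq:smol}, and contraction in weak norms was proved for the solvable kernels in \cite{CLT21}.

\medskip

We work with nonnegative measures $\mu$ on $(0,\infty)$ and write
\[
M_p(\mu):=\int x^p\mu(\mathrm dx),\qquad T_z(\mu):=\int(x-z)_+\,\mu(\mathrm dx),\qquad
\Delta\varphi(x,y):=\varphi(x+y)-\varphi(x)-\varphi(y).
\]
A \emph{solution} on $[t_0,\infty)$ is a measurable family $(f_t)_{t\ge t_0}$ of such measures, with $M_{1/8}(f_t)+M_1(f_t)$ locally bounded, such that
\begin{equation}\label{eq:weak}
\langle f_t,\varphi\rangle=\langle f_{t_0},\varphi\rangle+\frac12\int_{t_0}^t\iint K(x,y)\,\Delta\varphi(x,y)\,f_{t'}(\mathrm dx)f_{t'}(\mathrm dy)\d t'
\end{equation}
for every $\varphi$ that is $\frac12$-H\"older continuous on $[0,\infty)$ and vanishes at $0$. The \emph{rescaled solution} $\tilde f_t$ is defined by $\langle\tilde f_t,\varphi\rangle=s(t)\langle f_t,\varphi(\cdot/s(t))\rangle$. For densities this means $\tilde f(t,x)=s^2f(t,sx)$. A \emph{profile} is a measurable function $F\ge0$ with $M_1(F)=1$ and
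\begin{equation}\label{eq:profile}
z^2F(z)=J(z):=\iint_{x<z<x+y}xK(x,y)F(x)F(y)\d x\d y\qquad\text{for a.e. }z>0.
\end{equation}
This is the usual integrated form of the equation obtained by inserting \eqref{eq:selfsim} in \eqref{eq:smol}. We assume nothing else about $F$ at $0$ or at infinity.

\medskip

We make two assumptions. The first one is the customary power-like behaviour.

\begin{hyp}\label{hyp:power}
The kernel $K$ is symmetric and homogeneous of degree $\lambda$. There are $A\ge1$ and $\alpha,\beta\in\mathbb R$ with $\alpha+\beta=\lambda$ such that
\[
A^{-1}x^\alpha y^\beta\le K(x,y)\le Ax^\alpha y^\beta\qquad\text{for }0<x\le y.
\]
\end{hyp}

The second one says that $K$ varies slowly on a logarithmic scale.

\begin{hyp}\label{hyp:slow}
The kernel $K$ is of class $C^2$ on $(0,\infty)^2$, and for some $\e>0$
\[
x\,|\p_xK(x,y)|\le\e K(x,y),\qquad x^2\,|\p_x^2K(x,y)|\le\e K(x,y)\qquad\text{for all }x,y>0.
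\]
\end{hyp}

\begin{rem}
A small $\e$ does not force $K$ to be bounded above or below, nor to have homogeneity zero. Examples are:
\begin{itemize}
\item the kernels \eqref{eq:family} with $|\alpha|,|\beta|\le1$, for which $A=2$ and $\e=2\max\{|\alpha|,|\beta|\}$;
\item the kernels $(x+y)^\lambda$ with $|\lambda|\le1$, for which $A=2$ and $\e=2|\lambda|$;
\item the powers $K_0^\theta$, $0<\theta<1$, of any kernel $K_0$ that satisfies both hypotheses with constants $A$ and $L$, for which $\e=\theta(L+L^2)$.
\end{itemize}
\end{rem}

We can now state the main result.

\begin{thm}\label{thm:main}
For every $A\ge1$ there are $\e_0,a,C>0$, depending only on $A$, such that the following holds for every kernel that satisfies Hypotheses \ref{hyp:power} and \ref{hyp:slow} with $\e\le\e_0$.
\begin{enumerate}
\item[(i)] There is exactly one profile $F$.
\item[(ii)] For every nonnegative measure $f_0$ with $M_1(f_0)=1$ and $M_{1/8}(f_0)<\infty$ there is a unique solution on $[0,\infty)$ starting from $f_0$. The probability measures $x\tilde f_t(\mathrm dx)$ converge weakly to $xF(x)\d x$ as $t\to\infty$.
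\item[(iii)] If moreover $M_{5/4}(f_0)<\infty$, then whenever $s(t)\ge1$
\begin{equation}\label{eq:rate}
\int_0^\infty\big|T_z(\tilde f_t)-T_z(F)\big|\,\big(z^{-a}+z^{1/4}\big)\frac{\mathrm dz}z\le C\big(1+M_{5/4}(f_0)\big)\,s(t)^{-a}.
\end{equation}
\end{enumerate}
\end{thm}

Other values of the mass reduce to this case, because $Mf_{Mt}$ is a solution when $f_t$ is. The initial datum need not be close to the profile. It may be supported on the integers, so the discrete equation is included.

\medskip

We know of no published proof of the scaling hypothesis for a non-solvable kernel of nonzero homogeneity. For the product kernel we know of no earlier proof of either uniqueness or convergence, for any value of $\lambda\in(0,1)$. Theorem \ref{thm:main} gives both in the regime of \cite{MNV11}, and it treats the three classes together.

The theorem has two limitations. The threshold $\e_0$ is small and we have not computed it, so we do not reach the whole range $\lambda<1$ in \eqref{eq:family}. The convergence is also weak, as it must be for lattice data. The result of \cite{CT21} gives convergence in weighted $L^1$ spaces and needs no derivatives of the kernel, so it is not contained in ours.

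\medskip

For particular kernels the method gives explicit constants. For $K=(x+y)^\lambda$ with $0<\lambda<1/8$, and any solution of unit mass with locally bounded second moment, we show that
\begin{equation}\label{eq:explicit}
\int_0^\infty\big|T_z(\tilde f_t)-T_z(F)\big|\frac{\mathrm dz}{\sqrt z}\le\frac43M_{3/2}(f_0)\,s(t)^{-1/2}\qquad\text{for all }t>0.
\end{equation}

\medskip

The plan is as follows. Section \ref{sec:bounds} contains a priori bounds on solutions and profiles. In Section \ref{sec:harris} we derive the dominating linear equation and the form of Harris's argument that we need. The drift inequalities are proved in Section \ref{sec:lyapunov} and the lower bound on the absorption rate in Section \ref{sec:minor}. Section \ref{sec:proof} contains the proofs of Theorem \ref{thm:main} and of \eqref{eq:explicit}.

\section{Bounds on solutions and profiles}
\label{sec:bounds}

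From now on, except in the example that closes the paper, Hypotheses \ref{hyp:power} and \ref{hyp:slow} hold with $\e\le1/100$. \emph{All constants $c,C,C_1,\dots$ are positive and depend only on $A$.} Hypothesis \ref{hyp:slow} gives $|\log K(x,1)-\log K(1,1)|\le\e|\log x|$, so that
\[
|\alpha|,|\beta|\le\e,\qquad|\lambda|\le1/50.
\]
We write $s=s(t)$, note that $s'=s^\lambda$, and let $t_1=1/(1-\lambda)$ be the time at which $s=1$. We set
\[
Q_z(\mu):=\int\big(x^{1/2}-xz^{-1/2}\big)_+\,\mu(\mathrm dx).
\]
Given $C_1,C_2\ge1$, we consider the condition
\begin{equation}\label{eq:Qbound}
M_1(\mu)=1\quad\text{and}\quad Q_z(\mu)\le C_1z^{1/2-\lambda}\ \text{ for all }z>0,
\end{equation}
and we let $\cK$ be the set of measures that satisfy \eqref{eq:Qbound} and also $T_z(\mu)\le C_2z^{-1/2}$ for all $z>0$.

\begin{thm}[A priori bounds]\label{thm:apriori}
The constants $C_1,C_2$ can be chosen so that the following holds.
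\begin{enumerate}
\item[(i)] If $f$ is a solution on $[0,\infty)$ with $M_1(f_0)=1$, then for all $t>0$ the measure $\tilde f_t$ satisfies \eqref{eq:Qbound} and $T_z(\tilde f_t)\le T_{sz}(f_0)+C_2z^{-1/2}$ for all $z>0$.
\item[(ii)] If $f$ is a solution on $[t_1,\infty)$ with $f_{t_1}\in\cK$, then $\tilde f_t\in\cK$ for all $t\ge t_1$.
\item[(iii)] Every profile belongs to $\cK$.
\end{enumerate}
\end{thm}

Estimates of this kind are standard \cite{FL05,EMR05,EM06}. We prove them because we need constants that are independent of the exponents. The proof of the theorem comes after three lemmas.

We first record some elementary facts. Hypothesis \ref{hyp:power} gives
\begin{equation}\label{eq:Kmin}
K(x,y)\min\{x,y\}^p\le A(xy)^{(p+\lambda)/2}\qquad\text{for }1/2\le p\le1.
\end{equation}
The exponent $(p+\lambda)/2$ lies in $(1/8,1)$, so the integral in \eqref{eq:weak} converges. For $\varphi(x)=(x-z)_+$ we have
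\[
\Delta\varphi(x,y)=\omega(z;x,y):=\min\{x,y,z,(x+y-z)_+\},
\]
and for $\varphi(x)=\min\{x,z\}$ we have $\Delta\varphi=-\omega$. For $\varphi(x)=x\psi(x)$, the symmetry of $K$ gives $\frac12\iint K\Delta\varphi\,\mathrm d\mu\,\mathrm d\mu=-D_\psi(\mu)$, where
\[
D_\psi(\mu):=\iint xK(x,y)\big(\psi(x)-\psi(x+y)\big)\mu(\mathrm dx)\mu(\mathrm dy).
\]
Finally, if $F$ is a profile and $\psi$ is nonincreasing and locally Lipschitz, then \eqref{eq:profile} and Tonelli's theorem give
\begin{equation}\label{eq:profileweak}
\int_0^\infty x^2|\psi'(x)|F(x)\d x=D_\psi(F).
\end{equation}

\begin{lem}\label{lem:coercive}
Let $1/8\le p\le1/2$, $z>0$ and $\psi(x)=(x^{p-1}-z^{p-1})_+$. Every nonnegative measure $\mu$ satisfies $D_\psi(\mu)\ge cz^{\lambda-p}\langle\mu,x\psi\rangle^2$.
\end{lem}

\begin{proof}
For $j\ge0$ let $z_j=2^{-j}z$, $S_j=[z_{j+1},z_j)$ and $q_j=\int_{S_j}x\psi\d\mu\le z_j^p\mu(S_j)$. For $x,y\in S_j$ we have $K(x,y)\ge cz_j^\lambda$ and $\psi(x+y)\le\psi(3x/2)\le(2/3)^{1/2}\psi(x)$. Hence
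\[
D_\psi(\mu)\ge c\sum_jz_j^\lambda q_j\mu(S_j)\ge c\sum_jz_j^{\lambda-p}q_j^2.
\]
We conclude by the Cauchy--Schwarz inequality, since $\sum_jz_j^{p-\lambda}\le Cz^{p-\lambda}$.
\end{proof}

By this lemma with $p=1/2$, every solution satisfies
\begin{equation}\label{eq:Qode}
\frac{\mathrm d}{\mathrm dt}Q_z(f_t)\le-cz^{\lambda-1/2}Q_z(f_t)^2.
\end{equation}
We fix $C_1=\max\{1,2/c\}$. Then $\bar Q(t):=C_1z^{1/2-\lambda}s(t)^{\lambda-1}$ is a supersolution of \eqref{eq:Qode}.

\begin{lem}\label{lem:shells}
If $\mu$ satisfies \eqref{eq:Qbound}, then $\mu([z,2z])\le Cz^{-\lambda}$ for all $z>0$ and $M_p(\mu)\le C$ for $1/8\le p\le1$. Consequently, if $\tilde f_t$ satisfies \eqref{eq:Qbound}, then
\begin{equation}\label{eq:shells}
f_t([z,2z])\le Cz^{-\lambda}s^{\lambda-1},\qquad M_p(f_t)\le Cs^{p-1}\quad(1/8\le p\le1).
\end{equation}
\end{lem}

\begin{proof}
The integrand of $Q_{4z}$ is at least $cz^{1/2}$ on $[z,2z]$, which gives the first bound. For $M_p$ we sum this bound over the dyadic intervals in $(0,1]$ and use $x^p\le x$ on $[1,\infty)$. Rescaling gives \eqref{eq:shells}.
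\end{proof}

\begin{lem}\label{lem:profile}
If $F$ is a profile, then $f^*$ in \eqref{eq:selfsim} is a solution on $[t_0,\infty)$ for every $t_0>0$. Conversely, if a solution on $[t_1,\infty)$ of unit mass has $\tilde f_t$ independent of $t$, then $\tilde f_t$ is a profile.
\end{lem}

\begin{proof}
Let $F$ be a profile. We first show that $M_{1/8}(F)<\infty$. Let $\psi_0(x)=(x^{-7/8}-1)_+$, $0<\eta<1$ and $q=\int_\eta^1x\psi_0F<\infty$. We use \eqref{eq:profileweak} with $\psi(x)=\psi_0(\max\{x,\eta\})$. The left side is $\frac78\int_\eta^1x^{1/8}F\le q+1$. The right side is at least $D_{\psi_0}(F\1_{x\ge\eta})\ge cq^2$ by Lemma \ref{lem:coercive}. So $q\le C$ uniformly in $\eta$, as required.

Now let $F$ be any measure with $M_{1/8}(F)+M_1(F)<\infty$, and define $f^*$ and $J$ from it. Let $\psi$ be smooth, constant near $0$ and zero near infinity. Then
\[
\frac{\mathrm d}{\mathrm dt}\langle f_t^*,x\psi\rangle=s^\lambda\int z^2\psi'(sz)F(\mathrm dz),\qquad-D_\psi(f_t^*)=s^\lambda\int\psi'(sz)J(z)\d z.
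\]
Here $\psi'$ is an arbitrary element of $C_c^\infty(0,\infty)$. Therefore \eqref{eq:weak} holds for all the functions $\varphi=x\psi$ if and only if $z^2F(\mathrm dz)=J(z)\d z$. Every test function in \eqref{eq:weak} is a pointwise limit of such functions with bounded H\"older seminorms, so \eqref{eq:Kmin} and dominated convergence finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:apriori}]
Take $\varphi=\min\{x,z\}$ in \eqref{eq:weak} and let $z\to\infty$. Since $\omega\le\min\{x,y\}\1_{x+y>z}$, the bound \eqref{eq:Kmin} shows that mass is conserved. It follows that
\begin{equation}\label{eq:Tode}
\frac{\mathrm d}{\mathrm dt}T_z(f_t)=\frac12\iint K(x,y)\,\omega(z;x,y)f_t(\mathrm dx)f_t(\mathrm dy).
\end{equation}

For a solution of unit mass, $\tilde f_t$ satisfies \eqref{eq:Qbound} exactly when $Q_z(f_t)\le\bar Q(t)$ for all $z$. In cases (i) and (ii) this follows from \eqref{eq:Qode} by comparison. In case (iii), Lemma \ref{lem:profile} and comparison give $Q_z(f^*_t)\le\bar Q(t-t_0)$, and we let $t_0\to0$. Thus \eqref{eq:shells} holds in all three cases.

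For $x\le y$ we have $\omega\le x(2y/z)^{1/2}$, and so $K\omega\le Cz^{-1/2}(xy)^{3/4+\lambda/2}$. By \eqref{eq:shells}, the right side of \eqref{eq:Tode} is at most $Cz^{-1/2}s^{\lambda-1/2}$. Integrating in time, we find $C_2\ge1$ such that
\[
T_z(f_t)\le T_z(f_{t_0})+C_2z^{-1/2}\big(s(t)^{1/2}-s(t_0)^{1/2}\big).
\]
Since $T_z(\tilde f_t)=T_{sz}(f_t)$, this gives (i) with $t_0=0$ and (ii) with $t_0=t_1$. For (iii) we let $t_0\to0$ and use $T_z(f^*_{t_0})=T_{z/s(t_0)}(F)\to0$.
\end{proof}

\section{Harris's argument}
\label{sec:harris}

In this section and the next, $f^1$ and $f^2$ are two solutions of unit mass on a common time interval. We set
\[
g=f^1-f^2,\qquad m=\tfrac12(f^1+f^2),\qquad P(t,z)=T_z(f^1_t)-T_z(f^2_t)=-\int\min\{x,z\}\,g_t(\mathrm dx).
\]
Then $\p_z^2P=g$ and, locally uniformly in time,
\begin{equation}\label{eq:Psize}
P=O\big(\min\{z^{7/8},1\}\big),\qquad\p_zP=O\big(\min\{z^{-1/8},z^{-1}\}\big).
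\end{equation}
For a positive function $w$ and $y>0$ we define
\begin{multline*}
\cM_yw(x):=K(x,y)\big(w(x+y)-w(x)\big)\\
+2|\p_xK(x,y)|\int_x^{x+y}w(z)\d z+|\p_x^2K(x,y)|\int_0^\infty\omega(z;x,y)w(z)\d z.
\end{multline*}
We use the time $\tau=\log s(t)$, for which $\p_\tau=s^{1-\lambda}\p_t$. The dual operator of the dominating equation is
\[
\cL w(t,x):=s^{1-\lambda}\Big(\p_tw(t,x)+\int\cM_yw(t,x)\,m_t(\mathrm dy)\Big).
\]
We call a positive, locally Lipschitz weight $w(t,x)$ \emph{admissible} if for some $a\in(\e,1/4]$ we have $w+|\p_tw|+x|\p_xw|=O(x^{-1-a})$ on $(0,\infty)$, locally uniformly in $t>0$.

\begin{lem}[Domination]\label{lem:domination}
If $w$ is admissible, then $\int w|P|\d x$ is locally absolutely continuous in $\tau$ and
\[
\frac{\mathrm d}{\mathrm d\tau}\int_0^\infty w|P|\d x\le\int_0^\infty(\cL w)\,|P|\d x.
\]
\end{lem}

\begin{proof}
By \eqref{eq:Tode} and symmetry,
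\[
\p_tP(z)=\int\Gamma_y(z)\,m(\mathrm dy),\qquad\Gamma_y(z):=\int K(x,y)\,\omega(z;x,y)\,g(\mathrm dx).
\]
Fix $y$ and $z$. On $x>0$ we have $\p_x\omega=\1_{x<z<x+y}$ and $\p_x^2\omega=\delta_{z-y}\1_{y<z}-\delta_z$. For $k=0,1,2$, the $k$-th derivative of $x\mapsto K\omega$ is $O(x^{1-\e-k})$ at $0$ and $O(x^{\e-k})$ at infinity. By \eqref{eq:Psize} we can integrate by parts twice with no boundary terms:
\[
\Gamma_y(z)=K(z-y,y)P(z-y)\1_{y<z}-K(z,y)P(z)+\int_0^\infty\big(2\p_xK\,\1_{x<z<x+y}+\p_x^2K\,\omega\big)P(x)\d x.
\]
Multiply by $w(z)\operatorname{sign}P(z)$ and integrate in $z$. The second term gives $-\int wK(\cdot,y)|P|$, which is finite because $\e<a\le1/4$. Bounding the other terms by their absolute values, we get
\begin{equation}\label{eq:kato}
\int_0^\infty w(z)\operatorname{sign}P(z)\,\Gamma_y(z)\d z\le\int_0^\infty\cM_yw(x)\,|P(x)|\d x.
\end{equation}

It remains to integrate \eqref{eq:kato} against $m(\mathrm dy)$ and to exchange the integrals on both sides. On the left, $\int\omega w\d z=O(\min\{x,y\}^{1-a})$, so $\iint w|\Gamma_y|\d z\,m(\mathrm dy)$ is locally bounded in time by \eqref{eq:Kmin}. This justifies the exchange and the absolute continuity, and the left side becomes $\int w\,\p_t|P|\d z$. On the right, the negative part of $\cM_yw(x)$ is bounded by a multiple of
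\[
x^{-1-a}K(x,y)\min\{1,y/x\}\le Ax^{-5/4-a+\alpha}y^{1/4+\beta}.
\]
This is integrable against $|P(x)|\d x\,m(\mathrm dy)$, so Tonelli's theorem applies.
\end{proof}

The off-diagonal part of $\cM_y$ is positive, in the sense that
\begin{equation}\label{eq:maxprinciple}
w\le\bar w\ \text{ and }\ w(x)=\bar w(x)\quad\Longrightarrow\quad\cM_yw(x)\le\cM_y\bar w(x).
\end{equation}
Hence for $h>0$ the $h$-transform $V\mapsto\cL(hV)/h$ is the space-time generator of a jump process plus the potential $\cL h/h$. If $\cL h=-h/4$, this is a Markov process killed at rate $1/4$, and $\int h|P|$ decays. We shall only have an inequality, with an error that is controlled by a Lyapunov function $V$. Let then $h$ and $hV$ be admissible.

\begin{hyp}[Dual supersolution]\label{hyp:dual}
There are $\theta\ge0$ and a function $\varrho\ge0$ such that
\[
\cL h\le-\tfrac14h+\theta(1+V)h+\varrho.
\]
\end{hyp}

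\begin{hyp}[Foster--Lyapunov condition]\label{hyp:lyap}
There are $a\in(0,1/8]$ and $C_*\ge1$ such that
\[
\cL(hV)/h\le-2aV+C_*.
\]
\end{hyp}

We combine the two conditions with the weight $1+\delta V$, as in the proof of Harris's theorem by Hairer and Mattingly \cite{HM11}.

\begin{thm}[Contraction]\label{thm:harris}
Assume Hypotheses \ref{hyp:dual} and \ref{hyp:lyap}. Let $\delta=1/(16C_*)$ and suppose that $\theta\le a\delta$. Then $Z:=\int(1+\delta V)h|P|\d x$ satisfies
\[
\frac{\mathrm dZ}{\mathrm d\tau}\le-aZ+\int_0^\infty\varrho\,|P|\d x.
\]
\end{thm}

\begin{proof}
We have
\[
\cL(h+\delta hV)\le\big(-\tfrac14+\theta+\tfrac1{16}\big)h+(\theta-2a\delta)hV+\varrho\le-a(h+\delta hV)+\varrho,
\]
and Lemma \ref{lem:domination} applies.
\end{proof}

\section{Foster--Lyapunov condition}
\label{sec:lyapunov}

We now assume that $\tilde f^1_t$ and $\tilde f^2_t$ satisfy \eqref{eq:Qbound}, so that $m_t$ satisfies \eqref{eq:shells}. We evaluate $\cL$ on the two weights
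\[
h_-(t,x):=\frac1x\Big(\frac xs\Big)^{-a},\qquad h_+(t,x):=\frac1x\Big(\frac xs\Big)^{1/4},\qquad\text{where }16\e\le a\le\frac14.
\]
For $w(x)=x^{p-1}$ and $r=y/x$, Hypothesis \ref{hyp:slow} gives $\cM_yw(x)\le K(x,y)w(x)\Phi_p(r)$ with
\[
\Phi_p(r):=(1+r)^{p-1}-1+2\e\int_1^{1+r}v^{p-1}\d v+\e\int_0^{1+r}\min\{v,1,r\}\,v^{p-1}\d v.
\]

\subsection{The weight for small sizes}

Define the rescaled rate of absorption by larger clusters,
\[
B(t,x):=s^{1-\lambda}\int_{y\ge x}K(x,y)\,m_t(\mathrm dy).
\]

\begin{lem}\label{lem:small}
We have $\cL h_-\le\big(a+C\e/a-B/4\big)h_-$.
\end{lem}

\begin{proof}
Take $p=-a$ and let $\bar r=\min\{1,r\}$. Then $(1+r)^{-1-a}-1\le-\bar r/2$. The first integral in $\Phi_{-a}$ is at most $\min\{r,1/a\}$. The second is at most $\bar r^{1-a}\big(\frac1{1-a}+\frac1a\big)\le2\bar r^{3/4}/a$. Therefore
\[
\Phi_{-a}(r)\le-\frac12+\frac{4\e}a\le-\frac14\quad(r\ge1),\qquad\Phi_{-a}(r)\le\frac{2\e}ar^{3/4}\quad(r<1).
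\]
Splitting $(0,x)$ into dyadic intervals and using \eqref{eq:shells}, we find
\[
\int_{y<x}K(x,y)\Big(\frac yx\Big)^{3/4}m_t(\mathrm dy)\le Cs^{\lambda-1}\sum_{j\ge0}2^{-j(3/4-\beta)}\le Cs^{\lambda-1}.
\]
Since $\p_\tau h_-=ah_-$, the result follows.
\end{proof}

\subsection{The weight for large sizes}

\begin{lem}\label{lem:large}
We have $\cL h_+\le-\frac14h_++C\e(h_++h_-)$.
\end{lem}

\begin{proof}
Take $p=1/4$. For $r\le1$, convexity gives $(1+r)^{-3/4}-1\le-2r/5$, and the two integrals are at most $r$ and $5r$. So $\Phi_{1/4}(r)\le0$. For $r>1$ both integrals are at most $4(1+r)^{1/4}\le5r^{1/4}$, so $\Phi_{1/4}(r)\le15\e r^{1/4}$. By Hypothesis \ref{hyp:power} and \eqref{eq:shells},
\[
s^{1-\lambda}\int\cM_yh_+(x)\,m_t(\mathrm dy)\le15A\e\,s^{3/4-\lambda}x^{\alpha-1}M_{1/4+\beta}(m_t)\le\frac{C\e}x\Big(\frac xs\Big)^\alpha.
\]
This is at most $C\e(h_++h_-)$ because $-a\le\alpha\le1/4$. Finally $\p_\tau h_+=-h_+/4$.
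\end{proof}

The weight $h_+$ is not admissible, and $\int h_+|P|$ may be infinite if the data have no moment above the first. We therefore truncate it. For $\Lambda\ge1$ let
\[
h_\Lambda:=\min\{h_+,\Lambda^{a+1/4}h_-\}.
\]
This weight is admissible, and it equals $h_+$ exactly when $x\le\Lambda s$.

\begin{cor}\label{cor:dual}
If the term $C\e/a$ in Lemma \ref{lem:small} is at most $a$, then almost everywhere
\[
\cL h_\Lambda\le-\tfrac14h_\Lambda+C\e(h_\Lambda+h_-)+h_\Lambda\1_{x>\Lambda s}.
\]
\end{cor}

\begin{proof}
We use \eqref{eq:maxprinciple}. For $x<\Lambda s$ it gives $\cL h_\Lambda\le\cL h_+$, and Lemma \ref{lem:large} applies. For $x>\Lambda s$ it gives $\cL h_\Lambda\le\Lambda^{a+1/4}\cL h_-\le2ah_\Lambda\le\frac34h_\Lambda$.
\end{proof}

\section{Minorisation condition}
\label{sec:minor}

Lemma \ref{lem:small} yields Hypothesis \ref{hyp:lyap} once $B$ is bounded below for $x\ll s$. We shall take $f^2$ self-similar, so it is enough to prove such a bound for profiles. The bound determines $a$, and $\e$ must then be small compared with $a^2$. It is therefore essential that the bound does not degenerate as $\e\to0$.

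Let $F$ be any profile. By Theorem \ref{thm:apriori} and Lemma \ref{lem:shells}, we have $\int_0^zxF\le Cz^{1-\lambda}$ and $\int_{2z}^\infty xF\le2T_z(F)\le Cz^{-1/2}$. So there is $\eta_0\in(0,1)$, depending only on $A$, such that
\begin{equation}\label{eq:bulk}
\int_{\eta_0}^{1/\eta_0}xF(x)\d x\ge\frac12.
\end{equation}

\begin{thm}[Lower bound on the absorption rate]\label{thm:minor}
There are $\e_1>0$ and $c_0\in(0,1]$, depending only on $A$, such that if $\e\le\e_1$ then every profile satisfies
\[
\int_z^\infty K(z,y)F(y)\d y\ge c_0\qquad\text{for all }0<z\le\eta_0.
\]
\end{thm}

We treat the cases $\alpha\le0$ and $\alpha>0$ separately.

\subsection{Kernels of classes II and III}

\begin{proof}[Proof of Theorem \ref{thm:minor} for $\alpha\le0$]
For $z\le\eta_0\le y$ we have $K(z,y)\ge A^{-1}(z/y)^\alpha y^\lambda\ge A^{-1}y^\lambda$. The bound follows from \eqref{eq:bulk}.
\end{proof}

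\subsection{Kernels of class I}

Now let $\alpha>0$. Clusters of typical size then absorb a cluster of size $z$ only at a rate of order $z^\alpha$, and the bound must come from intermediate sizes. Define
\[
R(z):=z^\alpha\int_z^\infty y^\beta F(y)\d y,\qquad u(z):=z^{\lambda-1}\int_0^\infty xe^{-x/z}F(x)\d x.
\]
The absorption rate is at least $R(z)/A$, and $u(z)$ measures the mass below size $z$. As $z$ decreases, $u$ grows where $R$ is small, and $R$ decays where $u$ is small. This is the mechanism behind the oscillations found formally in \cite{MNV11}. We turn it into two inequalities which limit their depth.

\begin{lem}\label{lem:Ru}
We have $R\le C$ and $u\le C$ on $(0,\infty)$, and also $R(\eta_0)\ge c$ and $u(1)\ge c$. Moreover
\begin{equation}\label{eq:slowR}
R(z')\le(z'/z)^\alpha R(z)\qquad\text{for }z\le z'.
\end{equation}
\end{lem}

\begin{proof}
Inequality \eqref{eq:slowR} is clear, the lower bounds follow from \eqref{eq:bulk}, and the bound on $u$ follows from Lemma \ref{lem:shells}. To bound $R$, let $G=\int_z^\infty y^\beta F<\infty$ and use \eqref{eq:profileweak} with $\psi(x)=\max\{x,z\}^{\beta-1}$. For $z<x\le y$ we have $\psi(x)-\psi(x+y)\ge(1-2^{\beta-1})x^{\beta-1}$. Hence
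\[
(1-\beta)G\ge c\iint_{z<x\le y}x^{\alpha+\beta}y^\beta F(x)F(y)\d x\d y\ge\frac c2z^\alpha G^2,
\]
and $R(z)=z^\alpha G\le C$.
\end{proof}

\begin{lem}\label{lem:LV}
There are $\eta\in(0,1)$ and $C_3$, depending only on $A$, such that for all $0<z<z'$
\begin{gather}
\frac{zu'(z)}{u(z)}\le C_3R(\eta z)-\frac12,\label{eq:LV1}\\
\alpha\int_z^{z'}R(y)\frac{\mathrm dy}y\le C+C\int_z^{z'}u(y)\frac{\mathrm dy}y.\label{eq:LV2}
\end{gather}
\end{lem}

\begin{proof}
Let $\pi$ be the probability measure proportional to $xe^{-x/z}F(x)\d x$, and let $E=\int(x/z)\,\pi(\mathrm dx)$. Then $zu'/u=E-1+\lambda$. Identity \eqref{eq:profileweak} with $\psi(x)=e^{-x/z}$ reads
\[
E=\iint K(x,y)\big(1-e^{-y/z}\big)F(y)\d y\,\pi(\mathrm dx).
\]
By Hypothesis \ref{hyp:slow}, $K(x,y)\le(1+x/z)^\e K(\min\{x,z\},y)$. Since $\alpha>0$, Hypothesis \ref{hyp:power} bounds $K(\min\{x,z\},y)$ by $Az^\alpha y^\beta$ when $y\ge z$, and by $Az^\lambda(z/y)^\e$ when $y<z$. With Jensen's inequality we obtain
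\[
E\le A\big(R(z)+L(z)\big)(1+E)^{1/2},\qquad L(z):=z^\lambda\int_0^z\Big(\frac yz\Big)^{1-\e}F(y)\d y.
\]
Lemmas \ref{lem:shells} and \ref{lem:Ru} give $R+L\le C$. Hence $E\le C$, and then $E\le C(R(z)+L(z))$.

Let $\eta\in(0,1)$. By Lemma \ref{lem:shells}, the sizes $y\le\eta z$ contribute at most $C\eta^{1/2}$ to $L(z)$. The remaining sizes contribute at most $z^\lambda\int_{\eta z}^zF\le\eta^{-1}R(\eta z)$. Also $R(z)\le\eta^{-1}R(\eta z)$ by \eqref{eq:slowR}. Thus $E\le C\eta^{1/2}+C\eta^{-1}R(\eta z)$. Choosing $\eta$ so that the first term is at most $1/4$ gives \eqref{eq:LV1}.

For \eqref{eq:LV2} we integrate $yR'(y)=\alpha R(y)-y^{1+\lambda}F(y)$ and get
\[
\alpha\int_z^{z'}R(y)\frac{\mathrm dy}y\le R(z')+\int_z^{z'}x^\lambda F(x)\d x.
\]
The term $R(z')$ and the contribution of $x\in[z'/2,z']$ are bounded by $C$. If $z<z'/2$, the rest is controlled by
\[
\int_z^{z'}u(y)\frac{\mathrm dy}y\ge\int_z^{z'/2}xF(x)\int_x^{2x}e^{-1}y^{\lambda-2}\d y\d x\ge c\int_z^{z'/2}x^\lambda F(x)\d x.\qedhere
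\]
\end{proof}

\begin{lem}\label{lem:depth}
If $\e$ is small enough, depending only on $A$, then $|\log u|\le C_4/\alpha$ on $(0,1]$.
\end{lem}

\begin{proof}
Since $u\le C$ and $\log(1/\alpha)\le1/\alpha$, we need only consider points $z\le1$ with $u(z)<\alpha^2$. For small $\e$ we have $u(1)\ge c\ge\alpha^2$. So there is $z'\in(z,1]$ with $u(z')=\alpha^2$ and $u\le\alpha^2$ on $[z,z']$. Let $\ell=\log(z'/z)$. By \eqref{eq:LV2} and $R\le C$,
\[
\int_z^{z'}R(\eta y)\frac{\mathrm dy}y\le C\log\frac1\eta+\int_z^{z'}R(y)\frac{\mathrm dy}y\le\frac C\alpha+C\alpha\ell.
\]
Integrating \eqref{eq:LV1} over $[z,z']$, we find
\[
\log\frac{\alpha^2}{u(z)}\le\frac C\alpha+\Big(C\alpha-\frac12\Big)\ell.
\]
The last term is nonpositive for small $\e$, because $\alpha\le\e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:minor} for $\alpha>0$]
Let $M=8C_4$ and $z\le\eta_0$. If $ze^{M/\alpha}>\eta$, then \eqref{eq:slowR} gives
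\[
R(z)\ge z^\alpha R(\eta_0)\ge\eta e^{-M}R(\eta_0)\ge c.
\]
Otherwise the interval $I=[z/\eta,ze^{M/\alpha}/\eta]$ is contained in $(0,1]$. It has logarithmic length $M/\alpha$, and $R(\eta y)\le e^MR(z)$ for $y\in I$ by \eqref{eq:slowR}. We integrate \eqref{eq:LV1} over $I$ and use Lemma \ref{lem:depth}:
\[
-\frac{2C_4}\alpha\le\frac M\alpha\Big(C_3e^MR(z)-\frac12\Big).
\]
The factors $1/\alpha$ cancel, and $R(z)\ge e^{-M}/(4C_3)$. In both cases $\int_z^\infty K(z,y)F(y)\d y\ge R(z)/A\ge c$.
\end{proof}

\section{Proof of the main result}
\label{sec:proof}

We first construct solutions and one profile. The fixed point argument is that of \cite{EMR05,FL05}.

\begin{lem}\label{lem:existence}
If $\e$ is small enough, depending only on $A$, then every $f_0$ with $M_1(f_0)=1$ and $M_{1/8}(f_0)<\infty$ is the initial datum of a unique solution, and there is at least one profile.
\end{lem}

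\begin{proof}
\emph{Uniqueness.} Let $f^1$ and $f^2$ start from $f_0$, and let $N(t)=\int z^{-5/4}|P|\d z$. By \eqref{eq:Tode} and \eqref{eq:Kmin} with $p=3/4$, we have $N(t)=O(t)$ as $t\to0$. Theorem \ref{thm:apriori}(i) and Lemmas \ref{lem:domination} and \ref{lem:small} with $a=1/4$ give $N'\le C\e N/t$. Hence $N(t)\le(t/t')^{C\e}N(t')$ for $0<t'<t$. If $C\e<1$, letting $t'\to0$ gives $N=0$.

\emph{Compactness.} Let $f^n$ be solutions with $M_{1/8}+M_1$ uniformly bounded. By \eqref{eq:Kmin}, the functions $t\mapsto\langle f^n_t,\varphi\rangle$ are uniformly Lipschitz for each test function $\varphi$. So a subsequence converges vaguely for every $t$ to some $f_t$, and $x^qf^n_t\to x^qf_t$ weakly for every $q\in(1/8,1)$. The functions $\varphi(x)x^{-1/2}$ and $K\Delta\varphi\,(xy)^{-1/4-\lambda/2}$ are bounded and continuous. We can therefore pass to the limit in \eqref{eq:weak}, and $f$ is a solution.

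\emph{Existence.} We use the following consequence of \cite[Theorem 2.1]{N99}: for a measurable symmetric kernel bounded by a multiple of $x+y$, and an initial measure with compact support in $(0,\infty)$, there is a global mass-conserving solution. Apply it to the kernel $K\1_{x,y\ge1/n}$ and the datum $f_0\1_{[1/n,n]}$. The solution $f^n$ is supported in $[1/n,\infty)$, so it solves \eqref{eq:weak} with kernel $K$. Since $x^{1/8}$ is subadditive, $M_{1/8}(f^n_t)\le M_{1/8}(f_0)$. Compactness gives a solution starting from $f_0$.

\emph{A profile.} Give $\cK$ the topology of weak convergence of the probability measures $x\mu$. It is convex and contains $\delta_1$. It is closed, and it is tight by Lemma \ref{lem:shells} and the bound on $T_z$, so it is compact. For $\mu\in\cK$ let $S_\tau\mu=\tilde f_t$, where $f_{t_1}=\mu$ and $\tau=\log s(t)$. By Theorem \ref{thm:apriori}(ii), $S_\tau$ maps $\cK$ into itself. Uniqueness and the scaling invariance of \eqref{eq:smol} make $(S_\tau)$ a semigroup. It is continuous in $\tau$, and it is continuous in $\mu$ by compactness and uniqueness.

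By the Schauder--Tychonoff theorem, the sets of fixed points of $S_{2^{-n}}$ are nonempty. They are compact and decrease with $n$, so they have a common point. That point is fixed by every $S_\tau$, and it is a profile by Lemma \ref{lem:profile}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $F$ be a profile, let $f^1=f$ be the solution starting from $f_0$, and let $f^2=f^*$. By Theorem \ref{thm:apriori}, the results of Section \ref{sec:lyapunov} apply. Since $m\ge f^*/2$, Theorem \ref{thm:minor} gives $B(t,x)\ge c_0/2$ for $x\le\eta_0s$. We set
\[
a=\frac{c_0}{32},\qquad C_*=\eta_0^{-1/2},\qquad\delta=\frac1{16C_*}.
\]
These numbers depend only on $A$. We then choose $\e_0\le\min\{\e_1,a/16\}$ so small that Lemma \ref{lem:existence} holds, that $C\e_0/a\le a$ in Lemma \ref{lem:small}, and that $C\e_0\le a\delta$ in Corollary \ref{cor:dual}.

Let $\Lambda\ge1$, $h=h_\Lambda$ and $V=h_-/h_\Lambda$. Corollary \ref{cor:dual} gives Hypothesis \ref{hyp:dual} with $\theta\le a\delta$ and $\varrho=h\1_{x>\Lambda s}$. Lemma \ref{lem:small} gives
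\[
\cL h_-\le\big(2a-4a\1_{x\le\eta_0s}\big)h_-=-2ah_-+4a\1_{x>\eta_0s}h_-\le-2ah_-+C_*h,
\]
because $V\le C_*$ for $x>\eta_0s$. This is Hypothesis \ref{hyp:lyap}. Next, $\int\varrho\d x=\Lambda^{1/4}/a$, and Theorem \ref{thm:apriori} gives $|P|\le T_{\Lambda s}(f_0)+C_2\Lambda^{-1/2}$ on the support of $\varrho$. By Theorem \ref{thm:harris}, the quantity $Z_\Lambda=\int(h_\Lambda+\delta h_-)|P|\d x$ satisfies
\begin{equation}\label{eq:final}
\frac{\mathrm dZ_\Lambda}{\mathrm d\tau}\le-aZ_\Lambda+\frac1a\Big(\Lambda^{1/4}T_{\Lambda s}(f_0)+C_2\Lambda^{-1/4}\Big).
\end{equation}

\emph{Proof of (ii).} For fixed $\Lambda$ we have $T_{\Lambda s}(f_0)\to0$ as $\tau\to\infty$. So \eqref{eq:final} gives $\limsup Z_\Lambda\le C\Lambda^{-1/4}$. As $\Lambda$ is arbitrary,
\[
\int_0^\infty h_-|P|\d x=\int_0^\infty z^{-1-a}\big|T_z(\tilde f_t)-T_z(F)\big|\d z\longrightarrow0.
\]
Since $\langle\mu,\varphi\rangle=\int\varphi''(z)T_z(\mu)\d z$ for $\varphi\in C^2_c(0,\infty)$, the measures $\tilde f_t$ converge vaguely to $F$. All of them and $F$ have unit mass, so $x\tilde f_t\to xF$ weakly.

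\emph{Proof of (i).} Let $F'$ be another profile, and take $f_0=F'$. The solution is the self-similar solution with profile $F'$, evaluated at time $t+t_1$. Its rescaling converges to $F'$ because $s(t+t_1)/s(t)\to1$. It also converges to $F$ by the previous step, so $F'=F$.

\emph{Proof of (iii).} For $s\ge1$ we have $\Lambda^{1/4}T_{\Lambda s}(f_0)\le\int_{x>\Lambda}x^{5/4}f_0(\mathrm dx)$, which tends to $0$ as $\Lambda\to\infty$. We integrate \eqref{eq:final} from $\tau=0$ and let $\Lambda\to\infty$. By monotone convergence, $Z_\infty=\int(h_++\delta h_-)|P|\d x$ satisfies $Z_\infty(\tau)\le e^{-a\tau}Z_\infty(0)$. At $\tau=0$, Theorem \ref{thm:apriori} and Lemma \ref{lem:shells} give
\[
|P(z)|\le\min\big\{Cz^{7/8},\ T_z(f_0)+C_2z^{-1/2}\big\}.
\]
Since $\int z^{-3/4}T_z(f_0)\d z=\frac{16}5M_{5/4}(f_0)$, we get $Z_\infty(0)\le C(1+M_{5/4}(f_0))$. The left side of \eqref{eq:rate} is at most $Z_\infty(\tau)/\delta$, which completes the proof.
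\end{proof}

\paragraph{Explicit calculations for the kernel $(x+y)^\lambda$.}
Let $K=(x+y)^\lambda$ with $0<\lambda<1/8$. By \cite{FL05} there is a profile $F$ with finite moments of all orders larger than $\lambda$. Here $w(x)=x^{-1/2}$ is a dual supersolution with no error term, so no Lyapunov function is needed. Indeed, with $r=y/x$ and $v=\sqrt{1+r}$,
\[
\frac{\cM_yw(x)}{K(x,y)w(x)}=\frac1v-1+4\lambda\,\frac{v-1}{v^2}+\frac43\lambda(1-\lambda)\,\frac{v^3-1-r^{3/2}}{v^4}\le\Big(1-\frac1v\Big)(8\lambda-1)\le0,
\]
where we used $v^3-1\le3v^2(v-1)$ and $v\ge1$.

Let $f^1$ be a solution of unit mass with locally bounded second moment, and let $f^2=f^*$. Then $P=O(1/z)$ at infinity, so $\int wK(\cdot,y)|P|<\infty$ and \eqref{eq:kato} holds for this weight. Also $\int\omega w\d z=O(\min\{x,y\}\max\{x,y\}^{1/2})$, which justifies the exchange of integrals on its left side. Therefore $\int z^{-1/2}|P(t,z)|\d z$ is nonincreasing in $t$. At time $t_0$ it is at most $\frac43\big(M_{3/2}(f^1_{t_0})+M_{3/2}(f^*_{t_0})\big)$, which tends to $\frac43M_{3/2}(f_0)$ as $t_0\to0$. Rescaling gives \eqref{eq:explicit}.

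\end{document}
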